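# Chapman–Jouguet detonations without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Chapman–Jouguet (CJ) detonation front is exactly sonic relative to the gas behind it, so it lies outside Majda's theory of multidimensional fronts. We construct such detonations, locally in time, for the full Euler equations in any dimension, without symmetry or analyticity. We solve the Cauchy problem and the problem of ignition at a curved wall, where a centered Taylor wave follows the front. For a polytropic gas we also prove weak–strong uniqueness and a matching non-existence theorem. In a uniform gas, a wall without flat points launches a CJ detonation if and only if its mean curvature is positive.

## 1. Introduction

An explosive gas is ignited on the surface of a rigid body. In the classical model, a discontinuity moves away at the CJ speed, and an expansion behind it brings the normal velocity back to zero at the wall. We ask whether this flow exists for a body of general shape.

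**Previous results.**

- Zel'dovich [20] and Taylor [19] found the self-similar plane and spherical flows. The spherical flow has a square-root singularity at the front. Expansions behind curved CJ fronts, and necessary conditions for the CJ regime, were studied by Levin and his collaborators; see [1, 13].
- Majda [15] constructed multidimensional shocks. Costanzino, Jenssen, Lyng and Williams [5] constructed curved *strong* detonations. Both theories need a non-characteristic front.
- Multidimensional centered rarefaction waves were constructed by Alinhac [2], Luo and Yu [14], and Jia and Luo [9]. The last paper also treats configurations with a shock, which is separated from the fan.
- Sonic fronts have been treated in two independent variables. Colombo and Corli [4] work in one space dimension. Lai [11] treats steady plane flows of non-convex gases, and Lai and Sheng [12] treat self-similar plane flows.

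**What is new.** I know of no earlier existence theorem for the ignition problem without symmetry, or for sonic fronts with non-analytic data in three or more independent variables. Theorems 1 and 2 provide these. Theorem 3 proves uniqueness among weak solutions. Theorem 4 shows that the sign condition in Theorems 1 and 2 cannot be reversed, even for weak solutions. I do not claim the formal square-root expansion, or the sign condition it suggests, as new.

**Method.** The starting point is the idea of Lai [11]. A sonic front and the state on it are determined by the flow ahead. The front is an envelope of characteristics of the flow behind. That flow is singular, but it becomes regular in hodograph variables, provided a sign condition holds along the front.

In higher dimensions the hodograph map does not linearize the equations. We keep only its fold: the acoustic Riemann invariant varies like $z=\sqrt{2\xi}$, where $\xi$ is the depth behind the front. We then use $\sqrt z$ as the *evolution variable*. After one component is rescaled, the Euler equations become a symmetric hyperbolic Fuchsian system.

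The other tools are Fuchsian energy estimates [10, 17], Rendall's treatment of characteristic data [16], and relative energy [3, 6, 7].

## 2. Results

"Smooth" means $C^\infty$ up to the boundary. A function is *flat* on a set if all its derivatives, including the function itself, vanish there. The time $T>0$ may be decreased finitely many times.

The burnt gas has state $U=(p,u,s)\in\mathbb R^{d+2}$, $d\ge2$, and a smooth equation of state $\rho(p,s)>0$ with $c^{-2}=\partial_p\rho>0$. The Euler equations are

$$P(U):=A^0(U)\partial_tU+\sum_iA(U,e_i)\partial_iU=0,$$

$$A^0=\operatorname{diag}\Big(\frac1{\rho c^2},\rho I,1\Big),\qquad A(U,N)=(u\cdot N)A^0+\begin{pmatrix}0&N^T&0\\N&0&0\\0&0&0\end{pmatrix}.$$

For a unit vector $n$, the speed $u\cdot n+c$ has eigenvector $r_0(U,n)=(\rho c,n,0)$. We work in an open set of states where the fundamental derivative $\mathcal G=1+\rho c\,\partial_pc$ does not vanish.

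A *polytropic* gas has $p=\rho\theta$, internal energy $\theta/(\gamma-1)$, and $s=(\gamma-1)^{-1}\log(p\rho^{-\gamma})$, with $\gamma>1$. Then $\mathcal G=(\gamma+1)/2$.

Let $\mathcal O\subset\mathbb R^d$ be a bounded open set with smooth boundary $S$ and outer normal $\nu$. Near $S$, let $\sigma$ be the signed distance to $S$, positive outside, and let $y\in S$ be the foot point.

**Definition.** A *sonic front* is a smooth graph $\Sigma=\{\sigma=\psi(t,y),\ 0\le t\le T\}$ with $\psi(0,\cdot)=0$, together with a smooth state $U_\Sigma$ on $\Sigma$, such that the normal speed of $\Sigma$ is $u\cdot n+c$. Here $n$ is the spatial unit normal pointing toward increasing $\sigma$. The *defect* of the front is

$$K=\frac{Lp}{\rho c}+n\cdot Lu+c\,\operatorname{div}_\Sigma u,\qquad L=\partial_t+(u+cn)\cdot\nabla,$$

where $\operatorname{div}_\Sigma u=\operatorname{div}u-n\cdot(n\cdot\nabla)u$.

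All derivatives in $K$ are tangent to $\Sigma$. Every $C^1$ extension $U$ of $U_\Sigma$ satisfies

$$r_0\cdot P(U)=\rho K\quad\text{on }\Sigma.\tag{1}$$

So a solution that is $C^1$ up to $\Sigma$ has $K=0$. We call a sonic front *characteristic* if $K\equiv0$.

The jump relations and the CJ condition give the speed of a detonation, and the state behind it, as smooth functions of $n$ and of the state ahead. Given a smooth unburnt flow, $\psi$ therefore solves a Hamilton–Jacobi equation, and we obtain a sonic front for short times. The problem is to find the flow behind it.

### Ignition at a wall

Define the plane Taylor wave $R(X,y)$ by

$$\partial_XR=-\frac{r_0(R,\nu(y))}{\mathcal G(R)},\qquad R(0,y)=U_\Sigma(0,y).\tag{2}$$

We assume that it solves the plane ignition problem:

**(R)** For each $y$, the curve $R(\cdot,y)$ reaches $u\cdot\nu=0$ at some $X=b(y)>0$.

Since $\partial_X(u\cdot\nu)=-1/\mathcal G\neq0$, the function $b$ is unique and smooth.

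**Theorem 1 (ignition).** *Let $(\Sigma,U_\Sigma)$ be a sonic front satisfying* (R), *with $\mathcal GK>0$ at $t=0$. For some $T>0$ the Euler equations have a continuous solution $U$ on*
$$\Omega=\{0<t\le T,\ 0\le\sigma\le\psi\},$$
*with $U=U_\Sigma$ on $\Sigma$ and $u\cdot\nu=0$ on $S$. Two characteristic fronts, with $0<\psi_2<\psi_1<\psi$ for $t>0$, divide $\Omega$ into three regions.*

1. *In the layer $\psi_1\le\sigma\le\psi$, the solution is smooth in $(t,z,y)$, where $z=\sqrt{2(\psi-\sigma)}$. If $\delta$ is the distance to the front, then*
$$U=U_\Sigma-\frac{\sqrt{\mathcal GK\delta}}{\mathcal G}\,r_0+O(\delta),\qquad \psi-\psi_1=\tfrac14(\mathcal GK)|_{t=0}\,t^2+O(t^3).\tag{3}$$
2. *In the fan $\psi_2\le\sigma\le\psi_1$, it is smooth in $(t,X,y)$, where $X=(\psi_1-\sigma)/t$. It equals $R$ at $t=0$.*
3. *In the region $0\le\sigma\le\psi_2$, it is smooth in $(t,x)$.*

No compatibility or smallness condition is imposed. Either sign of $\mathcal G$ is allowed, so the theorem also gives multidimensional shock–fan composite waves behind post-sonic shocks in non-convex gases.

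### The Cauchy problem

Now there is no wall, and the burnt gas initially fills $\mathcal O$.

**Theorem 2.** *Let $(\Sigma,U_\Sigma)$ be a sonic front with $\mathcal GK>0$. There is exactly one formal solution $\widehat U=\sum_kz^kV_k(t,y)$ that begins as in (3).*

*Let $U^0$ be smooth inside $\mathcal O$ and smooth in $(z,y)$ near $S$, with Taylor series $\widehat U|_{t=0}$ at $z=0$. Then for some $T>0$ there is a solution behind $\Sigma$ with initial value $U^0$ and trace $U_\Sigma$. It is smooth away from $\Sigma$ and smooth in $(t,z,y)$ near $\Sigma$.*

By the first assertion, the condition on $U^0$ is necessary for a solution that is smooth in $(t,z,y)$ and begins as in (3).

### Uniqueness and non-existence

For the remaining results the gas is polytropic. Put $E=\rho|u|^2/2+p/(\gamma-1)$, and let $\Omega$ be the region behind $\Sigma$.

An *entropy solution behind $(\Sigma,U_\Sigma)$* is a measurable $U$, with values in a compact set of states, such that

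$$\int_\Omega J(U)\cdot\nabla_{t,x}\varphi=\int_\Sigma\varphi\,J(U_\Sigma)\cdot\mathbf n\tag{4}$$

for the currents $J=(\rho,\rho u)$, $(\rho u_i,\rho u_iu+pe_i)$ and $(E,(E+p)u)$. Here $\mathbf n$ is the outer space-time normal, and $\varphi$ is Lipschitz and vanishes near $t=0$ and $t=T$. For $J=(\rho s,\rho su)$ and $\varphi\ge0$ we require (4) with $\le$. If there is a wall, the momentum equations are tested only with vector fields tangent to it. The solutions of Theorems 1 and 2 are entropy solutions.

**Theorem 3 (uniqueness).** *Let $\bar U$ be the solution of Theorem 1 or 2. Let $U$ be an entropy solution behind the same front, with $s\ge\bar s-1$. Then for almost all $t_1<t_2$,*
$$\|(U-\bar U)(t_2)\|_{L^2}\le C\|(U-\bar U)(t_1)\|_{L^2}.$$
*In the ignition problem, $U=\bar U$.*

**Theorem 4 (non-existence).** *Suppose $K<0$ at a point of $\Sigma$ with $0<t<T$. Then in no neighborhood of that point is there an entropy solution that tends uniformly to $U_\Sigma$ at the front.*

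### A uniform gas

Let the unburnt gas be polytropic with the same $\gamma$, uniform and at rest, with sound speed $c_0$ and heat release $q>0$. Put $q'=(\gamma^2-1)q/2$. The CJ speed and the state behind the front are given by

$$D_*=\sqrt{c_0^2+q'}+\sqrt{q'},\qquad u_*=\frac{D_*^2-c_0^2}{(\gamma+1)D_*},\qquad c_*=D_*-u_*.$$

The front is $\sigma=D_*t$. On it $u=u_*\nu$ and $c=c_*$, while $p$ and $s$ are constant.

Let $k_i$ be the principal curvatures of $S$, and let $H=\sum k_i=\operatorname{div}\nu$. A *flat point* of $S$ is a point where all $k_i$ vanish.

**Corollary 5.** *If $H>0$ on $S$, the ignition problem has a CJ solution for a short time, unique in the sense of Theorem 3. If $H\le0$ at some point that is not flat, then on no time interval is there a CJ entropy solution continuous at the front.*

*Proof.* We have
$$K=c_*u_*\sum_i\frac{k_i}{1+D_*tk_i}.$$
The quantity $c-\frac{\gamma-1}2u\cdot\nu$ is constant along (2). It is positive because $c_*>\gamma u_*>0$, so (R) holds. If $H>0$, apply Theorems 1 and 3.

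At a point that is not flat, $K$ is strictly decreasing in $t$. If $H\le0$ there, then $K<0$ for all small $t>0$, and Theorem 4 applies. ∎

**Scope.** The existence results are local in time and use $C^\infty$ data. They do not cover a defect that vanishes somewhere. Uniqueness is among flows behind the CJ front. We do not construct the overdriven detonation that is expected where $K<0$.

## 3. Preliminaries

### Coordinates attached to a sonic front

Fix vector fields $Y_j$ spanning $TS$. Given a sonic front, put $\xi=\psi-\sigma$ and $N=-\nabla_x\xi$. In the coordinates $(t,\xi,y)$,

$$P(U)=\mathcal T(U)U+B(U)\partial_\xi U,\qquad \mathcal T=A^0\partial_t+\sum_jA^jY_j,\qquad B=\psi_tA^0-A(U,N).$$

The matrices are symmetric and smooth in $(t,\xi,y,U)$. The smallest eigenvalue of $B$ relative to $A^0$ is simple. It and its eigenvector are

$$\mu=\psi_t-u\cdot N-c|N|,\qquad r=-\frac{r_0(U,N/|N|)}{\mathcal G|N|},\qquad\text{so that}\quad r\cdot\nabla_U\mu=1.$$

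Put $\omega=r\cdot A^0r=2\rho/(\mathcal G|N|)^2$. Write $B'[V]$ for the $U$-derivative of $B$ in the direction $V$. On the front $\mu=0$, and hence

$$B\ge0,\qquad\ker B=\mathbb Rr,\qquad r\cdot B'[r]r=\omega.\tag{5}$$

The last identity follows by differentiating $Br=\mu A^0r$ in the direction $r$ and pairing with $r$. By (1),

$$r\cdot\mathcal T(U_\Sigma)U_\Sigma=-\kappa\omega,\qquad\kappa:=\tfrac12\mathcal G|N|K.\tag{6}$$

A second graph $\xi=h(t,y)$, carrying a state $U$, is sonic exactly when

$$h_t=\Lambda(t,h,y,U,d_yh):=\psi_t-u\cdot(N+\nabla_xh)-c|N+\nabla_xh|.\tag{7}$$

The function $\Lambda$ is smooth for small $d_yh$, and it equals $\mu$ when $d_yh=0$. When we solve a Hamilton–Jacobi equation by characteristics, we first extend its right side smoothly across the boundary of its domain.

### A Fuchsian lemma

Let $M=\{(X,y):y\in S,\ 0\le X\le\ell(y)\}$, with $\ell$ smooth and positive. Consider

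$$Q^\tau\,\tau\partial_\tau W+Q^X\partial_XW+\sum_jQ^jY_jW=F.\tag{8}$$

The $Q$'s and $F$ are smooth in $(\tau,X,y,W)\in[0,\tau_0]\times M\times\{|W|\le\delta_0\}$. The $Q$'s are symmetric, and $Q^\tau$ is positive definite. Put $F_0=F|_{W=0}$.

**Lemma 6.** *Suppose $F_0$ is flat at $\tau=0$.*

*(a) For some $\tau_1>0$, equation (8) has a smooth solution on $[0,\tau_1]\times M$ that is flat at $\tau=0$. The same holds with a closed manifold in place of $M$.*

*(b) Suppose also that $F_0$ is flat at $X=0$, and that $Q^X\ge0$ where $X=0$ and $W=0$. Then the solution can be chosen to vanish on $X=0$.*

*Proof.* First let the manifold be closed. For $\varepsilon>0$, solve (8) on $\tau\ge\varepsilon$ with $W_\varepsilon(\varepsilon)=0$. In the variable $\log\tau$ this is a regular symmetric hyperbolic system with uniformly bounded coefficients.

By the standard theory [18, Ch. 16], the solution stays smooth as long as $\|W_\varepsilon\|_{C^1}\le\delta_0/2$. During that time, for every large $k$, the usual energy $e_k\simeq\|W_\varepsilon\|_{H^k}^2$ satisfies
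$$\tau e_k'\le C_k\big(e_k+\|F_0\|_{H^k}^2\big),$$
with $C_k$ independent of $\varepsilon$. Since $F_0$ is flat,

$$e_k(\tau)\le C_k\int_0^\tau(\tau/\tau')^{C_k}\|F_0(\tau')\|_{H^k}^2\frac{d\tau'}{\tau'}\le C_{k,m}\tau^m\qquad\text{for every }m.$$

One fixed large $k$ closes the $C^1$ bound up to a time $\tau_1$ independent of $\varepsilon$. The estimates for all $k$ then hold up to $\tau_1$, and the equation gives the same bounds for the $\tau$-derivatives. By the Arzelà–Ascoli theorem, a subsequence converges as $\varepsilon\to0$ to a flat solution.

For $M$, rescale $X$ so that $\ell=1$. Extend the coefficients to $-\eta\le X\le1+\eta$, preserving the hypotheses. In case (b), extend $F_0$ by zero to $X<0$. Use a cutoff to make $Q^\tau=I$ and $Q^X=Q^j=0$, $F=0$ near both ends. Identifying the ends gives a closed manifold, and (a) follows.

In case (b), freeze the coefficients at $W=0$. The derivatives of $W$ are bounded, so on $X\le0$ it solves the frozen system with right side $O(|W|)$. The energy $e=\int_{-\eta\le X\le0}W\cdot Q^\tau W$ satisfies
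$$\tau e'\le Ce-\int_{X=0}W\cdot Q^XW\le Ce.$$
Thus $\tau^{-C}e$ is nonincreasing. It tends to zero as $\tau\to0$, so $e=0$. ∎

### The slip boundary problem

We use one further published result.

**Lemma 7 (Guès [8]).** *Let $\mathcal D$ be a bounded smooth open set. Let $U_a$ be a smooth state on $[0,T]\times\overline{\mathcal D}$ whose velocity is tangent to $\partial\mathcal D$. Let $f$ be smooth, with $f-P(U_a)$ flat at $t=0$. Then on a shorter time interval there is a smooth $U$ with $P(U)=f$, $U(0)=U_a(0)$, and velocity tangent to $\partial\mathcal D$.*

This is the local existence theorem for quasilinear symmetric systems with characteristic boundary, applied to $U-U_a$, which vanishes in the past. On states satisfying the slip condition, the boundary matrix has rank two and is independent of $U$. The slip condition is maximal dissipative. Finite propagation speed reduces a bounded domain to the half-space.

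## 4. The layer behind the front

**Proposition 8.** *Let $(\Sigma,U_\Sigma)$ be a sonic front with $\kappa>0$, and put $a=\sqrt\kappa$. For some $z_1>0$ there is a solution $U$, smooth in $(t,z,y)\in[0,T]\times[0,z_1]\times S$, with*
$$U=U_\Sigma+az\,r+O(z^2).$$

*Proof.* In this proof $r$, $\omega$, $B'$ and $B_0:=B$ are evaluated on the front. Since $\xi=z^2/2$, the equation is

$$\mathsf E(U):=zP(U)=B(U)\partial_zU+z\,\mathcal T(U)U=0.$$

**Step 1: the formal solution.** Take $U=U_\Sigma+zV_1$. The equation at order zero is $B_0V_1=0$, so $V_1=\alpha r$ for a scalar $\alpha$. By (5) and (6),
$$r\cdot\mathsf E(U)=z\,\omega(\alpha^2-\kappa)+O(z^2).$$
We choose $\alpha=a$. Then the following holds with $k=2$:

$$\mathsf E(U)=O(z^{k-1}),\qquad r\cdot\mathsf E(U)=O(z^k).\tag{9}$$

Suppose (9) holds for some $k\ge2$. Adding $z^kV(t,y)$ to $U$ changes $\mathsf E$ by

$$kz^{k-1}B_0V+az^k\big(kB'[r]V+B'[V]r\big)+O(z^{k+1}).$$

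Write $V=V^\perp+\alpha r$ with $V^\perp\perp r$. The coefficient of $z^{k-1}$ in $\mathsf E(U)$ lies in $r^\perp$, which is the range of $B_0$. So exactly one $V^\perp$ cancels it. The coefficient of $z^k$ in $r\cdot\mathsf E$ is then affine in $\alpha$, with slope $(k+1)a\omega\ne0$. So exactly one $\alpha$ cancels it. This gives (9) for $k+1$.

Later terms affect neither of these two coefficients. Hence the formal solution $\widehat U$ exists and is unique. By Borel's lemma there is a smooth $U_a(t,z,y)$ with Taylor series $\widehat U$. Then $\mathsf E(U_a)$ is flat at $z=0$.

**Step 2: the exact solution.** Let $\Pi(t,y)$ be the orthogonal projection onto $\mathbb Rr$. Put

$$z=\tau^2,\qquad\Gamma=\tau^{-1}\Pi+(I-\Pi),\qquad U=U_a+\tau^4\Gamma W.$$

The matrix $\tau\Gamma$ is smooth, so $U-U_a$ is $\tau^3$ times a smooth function of $(\tau,t,y,W)$. Also,
$$\tau\partial_\tau(\tau^4\Gamma W)=\tau^4\Gamma\big(\tau\partial_\tau W+(4-\Pi)W\big).$$

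Multiply the equation $2z\mathsf E(U)=B\,\tau\partial_\tau U+2\tau^4\mathcal TU=0$ by $\tau^{-4}\Gamma$. With $Q^\tau=\Gamma B(U)\Gamma$, it becomes

$$\begin{aligned}
Q^\tau\big(\tau\partial_\tau W+(4-\Pi)W\big)+2\tau^4\,\Gamma\,\mathcal T(U)(\Gamma W)={}&-2\tau^{-2}\Gamma\big(B(U)-B(U_a)\big)\partial_zU_a\\
&-2\Gamma\big(\mathcal T(U)-\mathcal T(U_a)\big)U_a\\
&-2\tau^{-2}\Gamma\,\mathsf E(U_a).
\end{aligned}\tag{10}$$

Both differences on the right are divisible by $\tau^3$. So the right side is smooth in $(\tau,t,y,W)$, and at $W=0$ it is flat at $\tau=0$. The coefficients $2\tau^4\Gamma A^0\Gamma$ and $2\tau^4\Gamma A^j\Gamma$ are smooth and symmetric.

Next,
$$B(U)=B_0+\tau^2aB'[r]+\tau^3\cdot(\text{smooth}),\qquad\Gamma B_0\Gamma=B_0.$$
Hence $Q^\tau$ is smooth. By (5),

$$Q^\tau|_{\tau=0}=B_0+a\,\Pi B'[r]\Pi=B_0+a\omega|r|^{-2}\Pi,$$

which is positive definite.

Thus (10) has the form (8), with $t$ in the role of $X$. Lemma 6(a) gives a solution $W$ that is flat at $\tau=0$. Then $\tau^4\Gamma W$ is also smooth and flat as a function of $z$. ∎

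Since $\delta=\xi/|N|+O(\xi^2)$, the expansion in Proposition 8 is the first formula in (3).

**Proof of Theorem 2.** Step 1 proves the assertion about $\widehat U$. For $z>0$, write the equation as

$$\partial_tU=-(A^0)^{-1}\Big(z^{-1}B\partial_zU+\sum_jA^jY_jU\Big).$$

This determines formal time derivatives $U^{(i)}$ at $t=0$ from $U^{(0)}=U^0$. Each is a differential expression in $U^0$ with at most a pole of finite order at $z=0$. Both $U^0-U_a(0)$ and $\mathsf E(U_a)$ are flat at $z=0$. By induction, so is each $U^{(i)}-\partial_t^iU_a(0)$.

By Borel's lemma in $t$, we can add to $U_a$ a function flat at $z=0$ so that $\partial_t^iU_a(0)=U^{(i)}$ for all $i$. Then $\mathsf E(U_a)$ is flat at both $z=0$ and $t=0$. The coefficient of $\partial_tW$ in (10) is $2\tau^4\Gamma A^0\Gamma\ge0$. Lemma 6(b) now gives a solution on $0\le z\le z_1$ with initial value $U^0$.

The classical local theory gives a smooth solution from the data on $\mathcal O\setminus\{z<z_1/4\}$. By finite propagation speed, the two solutions agree on $z_1/2\le z\le3z_1/4$ for small $t$. Together they form the required solution. ∎

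### The inner edge of the layer

We now begin the proof of Theorem 1. Decrease $T$ so that $\kappa>0$ on $\Sigma$, and let $U$ be given by Proposition 8. Put $h=\zeta^2/2$ in (7):

$$\zeta\zeta_t=\Lambda\big(t,\tfrac12\zeta^2,y,U(t,\zeta,y),\zeta\,d_y\zeta\big).$$

The right side is smooth in $(t,\zeta,y,d_y\zeta)$ and vanishes when $\zeta=0$. So it equals $\zeta\,G(t,\zeta,y,d_y\zeta)$ with $G$ smooth. Moreover $G(0,0,y,0)=a\,r\cdot\nabla_U\mu=a$.

The Hamilton–Jacobi problem $\zeta_t=G$, $\zeta(0,\cdot)=0$, has a smooth solution $\zeta=a(0,y)t+O(t^2)$. Define

$$\psi_1=\psi-\tfrac12\zeta^2,\qquad U_1(t,y)=U(t,\zeta(t,y),y).$$

This is a sonic front, smooth up to $t=0$. It satisfies $U_1(0,\cdot)=U_\Sigma(0,\cdot)$ and the second formula in (3).

For $t>0$ the solution is smooth near this front, so its defect vanishes by (1). By continuity the defect also vanishes at $t=0$. Thus $(\psi_1,U_1)$ is characteristic.

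## 5. The fan

We now use the notation of Section 3 for the front $(\psi_1,U_1)$. Write $B_1$ and $r_1$ for $B$ and $r$ on it. Put $X=\xi/t$. Choose $\eta>0$ so that $R$ is defined on $M=\{0\le X\le b(y)+\eta\}$.

**Proposition 9.** *There is a solution $U$, smooth in $(t,X,y)\in[0,T]\times M$, with $U|_{t=0}=R$ and $U|_{X=0}=U_1$.*

*Proof.* With $\partial_t$ now taken at fixed $X$, the equation is

$$\mathsf E(U):=tP(U)=t\,\mathcal T(U)U+(B-XA^0)(U)\,\partial_XU=0.$$

Because the front is characteristic, (5) and (6) give

$$U|_{X=0}=U_1\quad\Longrightarrow\quad r_1\cdot\mathsf E(U)|_{X=0}=0.\tag{11}$$

**Step 1: expansion at $t=0$.** In this step, coefficients are evaluated at $t=0$ and $U=R$. There $N=\nu$, so $\partial_XR=r$ and $\mu=X$. Hence $\mathcal N:=B-XA^0$ is nonnegative with kernel $\mathbb Rr$.

The function $U=R+U_1(t,y)-U_1(0,y)$ has trace $U_1$ and satisfies $\mathsf E(U)=O(t)$. Suppose inductively that $U$ has trace $U_1$ and that $\mathsf E(U)=t^kg+O(t^{k+1})$, with $k\ge1$. Adding $t^kV(X,y)$ changes $g$ by

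$$\mathcal L_kV=kA^0V+\mathcal N\partial_XV+\mathcal N'[V]r.$$

Differentiating $\mathcal Nr=0$ in $X$ gives $\mathcal N\partial_Xr+\mathcal N'[r]r=A^0r$. Therefore, for any scalar function $\alpha$,

$$\mathcal L_k(\alpha r)=(k+1)\alpha A^0r.$$

Let $\mathbf e$ be the matrix with columns $(-\rho c\nu_i,e_i,0)$, $1\le i\le d$, and $(0,0,1)$. These columns form a basis of the $A^0$-orthogonal complement of $r$. Write $V=\alpha r+\mathbf e\beta$. Pairing the equation $\mathcal L_kV=-g$ with $\mathbf e$ and with $r$ gives

$$(\mathbf e^T\mathcal N\mathbf e)\,\partial_X\beta+C_1\beta=-\mathbf e^Tg,\qquad(k+1)\omega\alpha+C_2\beta=-r\cdot g,$$

with smooth matrices $C_1$ and $C_2$.

Since $\mathbf e^T\mathcal N\mathbf e>0$, the first equation is a regular linear ODE. Solve it on $M$ with $\beta|_{X=0}=0$. The second equation then determines $\alpha$, and $\alpha|_{X=0}=0$ by (11). So $V$ vanishes on $X=0$, and the induction continues.

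A Borel sum in $t$ gives a function $U$ with trace $U_1$ such that $\mathsf E(U)$ is flat at $t=0$.

**Step 2: expansion at $X=0$.** All corrections in this step will be flat at $t=0$, so $\mathsf E$ stays flat there. By (11), the following holds with $k=1$:

$$\mathsf E(U)=O(X^{k-1}),\qquad r_1\cdot\mathsf E(U)=O(X^k).\tag{12}$$

Adding $X^kV(t,y)$ changes $\mathsf E$ by

$$kX^{k-1}B_1V+X^k\big(t\,\mathcal T(U_1)V+q_k(t,y,V)\big)+O(X^{k+1}).\tag{13}$$

Here $q_k$ is a polynomial in $V$ with smooth coefficients and no constant term. It has degree at most two for $k=1$, and it is linear for $k\ge2$.

Write $V=V^\perp+\alpha r_1$. As in Section 4, choose $V^\perp$ to cancel the coefficient of $X^{k-1}$. This $V^\perp$ is flat at $t=0$. The coefficient of $X^k$ in $r_1\cdot\mathsf E$ vanishes if $\alpha$ solves a scalar equation

$$\omega\,t\partial_t\alpha+t\sum_j(r_1\cdot A^jr_1)Y_j\alpha=F_k(t,y,\alpha),$$

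where $F_k(t,y,0)$ is flat at $t=0$. Lemma 6(a), on the closed manifold $S$, gives a flat solution. For $k\ge2$ the equation is linear, and it is regular for $t>0$. Its solution therefore extends to the whole time interval fixed at the step $k=1$. This proves (12) for $k+1$.

Add the corrections as a Borel sum $\sum_k\chi(X/\varepsilon_k)X^kV_k$ that converges in $C^\infty$, where $\chi$ is a cutoff equal to 1 near 0. The sum is flat at $t=0$. We obtain $U_a$ with $U_a|_{t=0}=R$ and $U_a|_{X=0}=U_1$, such that $\mathsf E(U_a)$ is flat at both $t=0$ and $X=0$.

**Step 3: the exact solution.** The equation $\mathsf E(U_a+W)=0$ has the form (8), with
$$\tau=t,\qquad Q^\tau=A^0,\qquad Q^X=B-XA^0,\qquad F_0=-\mathsf E(U_a).$$
Where $X=0$ and $W=0$, we have $Q^X=B_1\ge0$. Lemma 6(b) completes the proof. ∎

### The inner edge of the fan

Put $h=tX_2(t,y)$ in (7):

$$t\,\partial_tX_2=\Lambda\big(t,tX_2,y,U(t,X_2,y),t\,d_yX_2\big)-X_2.$$

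The right side vanishes identically at $t=0$, because $\mu=X$ on $R$. Dividing by $t$ gives a regular Hamilton–Jacobi equation. Solve it with $X_2(0,\cdot)=b$, and define

$$\psi_2=\psi_1-tX_2,\qquad U_2(t,y)=U(t,X_2(t,y),y).$$

As before, $(\psi_2,U_2)$ is a smooth characteristic front. By (R), it has $u\cdot\nu=0$ at $t=0$. Hence
$$\partial_t\psi_2(0,y)=c_w(y):=c(U_2(0,y))>0.$$

## 6. The region next to the wall

We now use the notation of Section 3 for the front $(\psi_2,U_2)$. Write $B_2$ and $r_2$ for $B$ and $r$ on it. The wall is $\xi=\psi_2=c_wt+O(t^2)$.

**Step 1: an approximate solution.** The function $U=U_2(t,y)$ satisfies the following with $k=1$:

$$P(U)=O(\xi^{k-1}),\qquad r_2\cdot P(U)=O(\xi^k),\qquad u\cdot\nu|_{\sigma=0}=O(t^k).\tag{14}$$

Add $\xi^k(V^\perp+\alpha r_2)$. The change in $P$ has the form (13), with $\xi$, $B_2$ and $\mathcal T(U_2)$ in place of $X$, $B_1$ and $t\mathcal T(U_1)$. Choose $V^\perp$ as before.

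The first two conditions in (14) then hold for $k+1$ if $\alpha$ solves a regular scalar transport equation. This equation is semilinear for $k=1$ and linear for $k\ge2$. So all these equations can be solved on one time interval, with arbitrary smooth initial values.

The coefficient of $t^k$ in $u\cdot\nu|_{\sigma=0}$ is affine in $\alpha(0,y)$, with slope $-c_w^k/\mathcal G\ne0$. Choose $\alpha(0,y)$ to cancel it. This gives (14) for $k+1$.

A Borel sum gives a smooth state $U_a$ on a collar $0\le\sigma\le\sigma_0$, for $0\le t\le T$. On $\sigma=\psi_2$ it equals $U_2$, and $P(U_a)$ is flat there. The function $g=u_a\cdot\nu|_{\sigma=0}$ is flat at $t=0$.

Subtract $g(t,y)\chi(\sigma/t)\nu$ from $u_a$, where $\chi(0)=1$ and $\chi=0$ on $[\frac12\min c_w,\infty)$. This correction is smooth because $g$ is flat. It vanishes near $\sigma=\psi_2$ for small $t>0$. Also cut off $u_a$ near $\sigma=\sigma_0$. The properties on $\sigma=\psi_2$ are unchanged, and $u_a$ is now tangent to both boundaries of the collar.

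**Step 2: the exact solution.** Following the idea of [16], define

$$f=P(U_a)\ \text{ for }\sigma\ge\psi_2,\qquad f=0\ \text{ for }\sigma\le\psi_2.$$

Then $f$ is smooth. The difference $f-P(U_a)$ is flat on $\{\sigma\ge\psi_2\}$, and this set contains the slice $t=0$. Lemma 7 gives a smooth $U$ with $P(U)=f$, $U(0)=U_a(0)$, and the slip condition.

In the region $\psi_2\le\sigma\le\sigma_0$, the difference $W=U-U_a$ satisfies

$$A^0(U_a)\partial_tW+\sum_iA(U_a,e_i)\partial_iW=O(|W|),\qquad W(0)=0.$$

Consider its $L^2$ energy in this region. The flux through $\sigma=\sigma_0$ vanishes by the slip condition. The outward flux through $\sigma=\psi_2$ is a positive multiple of $W\cdot B_2W\ge0$. Gronwall's inequality gives $W=0$ in the region.

Thus $U=U_2$ on $\sigma=\psi_2$. On $0\le\sigma\le\psi_2$, the function $U$ solves the Euler equations and satisfies the wall condition.

The layer, the fan and the wall solution have the same traces on $\sigma=\psi_1$ and $\sigma=\psi_2$. Together they form a continuous, piecewise smooth solution on $\Omega$. This proves Theorem 1. ∎

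## 7. Uniqueness

From now on the gas is polytropic. For a comparison state $\bar U$, put

$$w=u-\bar u,\qquad\lambda=\frac{\gamma-1}{\gamma}(s-\bar s),\qquad\bar g=\frac{\bar c^2}{\gamma-1}-\bar\theta\bar s.$$

The relative energy and its flux are

$$\mathcal E=E-\bar u\cdot\rho u+\big(\tfrac12|\bar u|^2-\bar g\big)\rho-\bar\theta\rho s+\bar p=\tfrac12\rho|w|^2+\mathcal I,\qquad\mathcal F=\mathcal Eu+(p-\bar p)w.$$

Using $\bar c^2\rho e^\lambda=\gamma p^{1/\gamma}\bar p^{1-1/\gamma}$, we find

$$\begin{aligned}(\gamma-1)\mathcal I&=p+(\gamma-1)\bar p-\bar c^2\rho(1+\lambda)\\&=\big[p+(\gamma-1)\bar p-\gamma p^{1/\gamma}\bar p^{1-1/\gamma}\big]+\bar c^2\rho\,(e^\lambda-1-\lambda).\end{aligned}\tag{15}$$

The bracket is nonnegative by the arithmetic–geometric mean inequality. It follows that $\mathcal E\simeq|U-\bar U|^2$ on compact sets of states.

Let $U$ be an entropy solution. Test (4) with a nonnegative function times the coefficients of $E$, $\rho u$, $\rho$ and $\rho s$ in $\mathcal E$. Put $D=\partial_t+u\cdot\nabla$ and $\bar D=\partial_t+\bar u\cdot\nabla$. Since $d\bar g=d\bar p/\bar\rho-\bar s\,d\bar\theta$, we obtain

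$$\partial_t\mathcal E+\operatorname{div}\mathcal F\le g_0:=-\rho w\cdot D\bar u-\frac\rho{\bar\rho}D\bar p-\rho(s-\bar s)D\bar\theta-(p-\bar p)\operatorname{div}\bar u+\bar D\bar p.\tag{16}$$

This does not require $\bar U$ to be a solution. If $\bar U=U_\Sigma$ on $\Sigma$, there is no boundary term on $\Sigma$, because $(\mathcal E,\mathcal F)$ vanishes at $U=\bar U$. If $\bar u\cdot\nu=0$ on the wall, there is none on the wall.

**Proof of Theorem 3.** Away from $t=0$, the solution $\bar U$ is continuous and belongs to $W^{1,1}$, since $\xi^{-1/2}$ is integrable. It is also smooth near the wall. So the test functions just used can be approximated, uniformly and in $W^{1,1}$, by admissible ones. As $U$ is bounded, (16) holds.

The solution $\bar U$ satisfies
$$\bar D\bar u=-\nabla\bar p/\bar\rho,\qquad\bar D\bar p=-\gamma\bar p\operatorname{div}\bar u,\qquad\bar D\bar\theta=-(\gamma-1)\bar\theta\operatorname{div}\bar u.$$
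Substituting these into (16) gives

$$-g_0=\rho\,w\cdot(w\cdot\nabla)\bar u+(\gamma-1)\mathcal I\operatorname{div}\bar u+\rho(s-\bar s)\,w\cdot\nabla\bar\theta.$$

The gradient of $\bar U$ is unbounded, but it has the form

$$\nabla_x\bar U=m\;r_0(\bar U,n)\otimes n+O(1),\qquad m\ge0,\quad|n|=1.\tag{17}$$

Indeed, in the layer Proposition 8 gives (17) with $m=a/(\mathcal Gz)$. In the fan, Proposition 9 and (2) give it with $m=1/(\mathcal Gt)$ and $n=\nu$. Elsewhere we take $m=0$.

In particular,
$$\nabla\bar u=m\,n\otimes n+O(1),\qquad\nabla\bar\theta=m\,\frac{(\gamma-1)\bar\theta}{\bar c}\,n+O(1).$$
Put $w_n=w\cdot n$. Then $-g_0=mZ+O(\mathcal E)$, where by (15)

$$Z=\rho w_n^2+\rho\bar c\lambda w_n+(\gamma-1)\mathcal I\ \ge\ \rho\bar c^2\Big(e^\lambda-1-\lambda-\frac{\lambda^2}4\Big).$$

The hypothesis $s\ge\bar s-1$ gives $\lambda\ge-1$. Hence
$$e^\lambda-1-\lambda\ge\frac{\lambda^2}2+\frac{\lambda^3}6\ge\frac{\lambda^2}3,$$
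and so $Z\ge0$.

Therefore $\frac d{dt}\int\mathcal E\,dx\le C\int\mathcal E\,dx$ in the sense of distributions. Gronwall's inequality gives the stated estimate.

In the ignition problem, the slice at time $t_1$ has volume $O(t_1)$, and $U$ is bounded. Letting $t_1\to0$ gives $U=\bar U$. ∎

## 8. Non-existence

**Proof of Theorem 4.** Suppose that such a solution $U$ exists. Extend $U_\Sigma$ and $n$ independently of $\xi$, and call the extended state $\bar U$. We construct a current whose flux away from the front is nonnegative but whose source is negative.

Put $\beta=(\gamma-1)/\bar c$. Combine the differences $J(U)-J(\bar U)$ of the mass, momentum and energy currents, with coefficients

$$-\bar u\cdot n+\tfrac12\beta|\bar u|^2,\qquad n-\beta\bar u,\qquad\beta.$$

The resulting current $(\mathcal K^0,\mathcal K)$ is

$$\mathcal K^0=\rho w_n+\tfrac12\beta\rho|w|^2+\frac{p-\bar p}{\bar c},\qquad\mathcal K=\mathcal K^0u+(p-\bar p)n+\frac{(\gamma-1)p+\bar p}{\bar c}\,w.$$

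By (4), its divergence is a smooth function $g_1(t,x,U)$, and there is no boundary term on $\Sigma$. The same combination of the quantities $\operatorname{div}_{t,x}J(\bar U)$ equals $r_0\cdot P(\bar U)$. So (1) gives $g_1(t,x,\bar U)=-\bar\rho K$ on $\Sigma$. Also, $g_0$ in (16) vanishes at $U=\bar U$.

For $\varepsilon>0$, put $\mathcal J=(\mathcal E,\mathcal F)-\varepsilon(\mathcal K^0,\mathcal K)$ and $g=g_0-\varepsilon g_1$. For test functions $\varphi\ge0$,

$$-\int_\Omega\mathcal J\cdot\nabla_{t,x}\varphi\le\int_\Omega g\,\varphi,\qquad\text{and}\qquad g(t,x,\bar U)=\varepsilon\bar\rho K\ \text{ on }\Sigma.\tag{18}$$

On $\Sigma$ we have $\nabla_{t,x}\xi=|N|(\bar u\cdot n+\bar c,-n)$. Write $\mathcal J\cdot(\nabla_{t,x}\xi)|_\Sigma=|N|(\Phi_1+\varepsilon\Phi_2)$. Expanding at $U=\bar U$, with the help of (15), gives

$$\Phi_1=\frac{\bar\rho\bar c}2\Big|w-\frac{p-\bar p}{\bar\rho\bar c}\,n\Big|^2+\frac{\bar\rho\bar c^3\lambda^2}{2(\gamma-1)}+O(|U-\bar U|^3),$$

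$$\Phi_2=\bar\rho w_n^2+\frac\gamma{\bar c}(p-\bar p)w_n-\bar c(\rho-\bar\rho)w_n-\frac{\gamma-1}2\bar\rho|w|^2+O(|U-\bar U|^3).$$

Neither function has a constant or linear term. The quadratic part of $\Phi_1$ is nonnegative, with kernel $\mathbb Rr_0$. The quadratic part of $\Phi_2$ takes the value $\bar\rho(\gamma+1)/2>0$ at $r_0$.

Fix $\varepsilon$ so small that the quadratic part of $\Phi_1+\varepsilon\Phi_2$ is positive definite near the given point. Then $\Phi_1+\varepsilon\Phi_2\ge0$ there whenever $|U-\bar U|$ is small.

Choose a smooth $\varphi_0(t,y)\ge0$, not identically zero, supported near the given point in the set where $K<0$. In (18), take
$$\varphi=\varphi_0\,(1-\xi/h)_+.$$
Let $\eta(h)$ be the essential supremum of $|U-\bar U|$ on the support of $\varphi$. By assumption $\eta(h)\to0$ as $h\to0$.

On this support $|\mathcal J|\le C\eta(h)$, and $\nabla_{t,x}\xi$ differs by $O(h)$ from its value on $\Sigma$. So $\mathcal J\cdot\nabla_{t,x}\xi\ge-Ch\,\eta(h)$ for small $h$. The left side of (18) is therefore

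$$\int_{0<\xi<h}\Big(\frac{\varphi_0}h\,\mathcal J\cdot\nabla_{t,x}\xi-\Big(1-\frac\xi h\Big)\mathcal J\cdot\nabla_{t,x}\varphi_0\Big)\ge-Ch\,\eta(h).$$

For small $h$, the function $g$ is bounded above by a negative constant on the support. So the right side of (18) is at most $-c'h$ for some $c'>0$. Dividing by $h$ and letting $h\to0$ gives a contradiction. ∎
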